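\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\disteq}{\overset{d}{=}}
\DeclareMathOperator{\Var}{Var}

\title{Scaling limits of the log-gamma polymer\\ in a half-space and on a strip}
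\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the half-space log-gamma polymer at fixed temperature converges to the half-space directed landscape, in the subcritical phase and throughout the critical window. We then construct the directed landscape on a strip with two arbitrary boundary parameters, as the common limit of the log-gamma polymer and exponential last passage percolation. The proof swaps parameters two columns at a time, a step that resembles the geometric RSK replacement of \cite{Lou}. This trades the boundary weights for one extra column and lets us import the full-space limit.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The directed landscape of Dauvergne, Ortmann, and Vir\'ag \cite{DOV} is the conjectured scaling limit of models in the KPZ class. Convergence to it is known for exponential last passage percolation (LPP) \cite{DV}. It was proved in \cite{Zha25} for the log-gamma polymer of Sepp\"al\"ainen \cite{Sep}.

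A wall changes the limit, in a way that depends on the weights placed along it. This was first shown by Baik and Rains \cite{BR}. Dauvergne and Zhang \cite{DZ} recently constructed the half-space directed landscape as the limit of exponential LPP and of colored TASEP, and Chen \cite{Che} proved convergence of half-space polynuclear growth. These are zero-temperature models. The framework of \cite{DZ} takes convergence to the half-space KPZ fixed point as an input, and \cite[Remark~1.5]{DZ} lists the log-gamma polymer among the models for which new ideas are likely to be needed.

For the half-space log-gamma polymer, Imamura, Mucciconi, and Sasamoto \cite{IMS} found the one-point limit when both endpoints lie on the wall. Barraquand, Corwin, and Das \cite{BCD24} proved tightness of the free energy profile near the wall. Zhang \cite{Zha26} proved convergence to the full-space landscape at distances much larger than $N^{2/3}$ from the wall. At distances of order $N^{2/3}$, even the one-point limit has remained unidentified; see the discussion in \cite{DDY}.

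With two walls, the stationary measures of LPP and of the polymer were found by Barraquand, Corwin, and Yang \cite{BCY}. The stationary measures of a conjectural KPZ fixed point on an interval, indexed by two boundary parameters, are described in \cite{BLD,BWW}. We know of no construction of this two-parameter family of processes, even from LPP. Its periodic analogue was constructed by Aggarwal, Corwin, and Schmid \cite{ACS}, who glue together pieces of full-space landscapes.

In this paper we obtain the full scaling limit of the polymer with one wall, and of both models with two walls. A related work is that of Lou \cite{Lou}. He uses the geometric RSK (gRSK) correspondence to replace a region of a half-space environment by a full-space region, and so transfers the invariances of \cite{Dau} to the half-space. We use a replacement of two adjacent columns to transfer a scaling limit.

\subsection{Setup and notation}

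We treat two models together. Each has laws $\nu_a$, $a>0$, with means $\mu(a)$, an operation $\oplus$, and a bulk parameter $\theta$.
\begin{enumerate}
\item In the \emph{log-gamma polymer}, $\nu_a$ is the law of $-\log g$ with $g\sim\mathrm{Gamma}(a)$, and $x\oplus y=\log(e^x+e^y)$. Here $\mu=-\Gamma'/\Gamma$, and $\theta>0$ is arbitrary and fixed.
\item In \emph{exponential LPP}, $\nu_a=\mathrm{Exp}(a)$ and $x\oplus y=\max(x,y)$. Here $\mu(a)=1/a$ and $\theta=1/2$.
\end{enumerate}
A \emph{weight of parameter $a$} is a variable $X-\mu(\theta)$ with $X\sim\nu_a$. Its law is stochastically decreasing in $a$. Weights at different sites of $\Z^2$ are independent.

The site $(i,j)$ has \emph{time} $i$ and \emph{level} $i-j$. For $m<n$, a \emph{path} from $(k,m)$ to $(l,n)$ is a sequence of integers
\[
k=k_m,\ k_{m+1},\ \dots,\ k_n=l,\qquad k_i\le k_{i-1}+1 .
\]
In column $i>m$ it collects the weights at levels $k_i,\dots,k_{i-1}+1$. These are the usual up-right paths from the site $(m+1,m-k)$ to the site $(n,n-l)$. The \emph{free energy} of a set of paths is the $\oplus$-sum of their total weights. We write $F(k,m;l,n)$ for the free energy of all allowed paths from $(k,m)$ to $(l,n)$. Put
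\[
h=(\mu''(\theta)N)^{1/3},\qquad q=\frac{2h^2}{|\mu'(\theta)|},\qquad W=\fl q .
\]
We consider three geometries.
\begin{itemize}
\item In the \emph{full space}, all paths are allowed and all weights have parameter $2\theta$.
\item In the \emph{half-space}, we require $k_i\ge0$, and the weights at level $0$ have parameter $\theta+c$.
\item In the \emph{strip}, we also require $k_i\le W$, and the weights at level $W+1$ have parameter $\theta+c'$.
\end{itemize}
In these three cases we write $\cL_N$, $\cH_N$, and $\cS_N$, respectively, for the function
\[
(x,s;y,t)\longmapsto h^{-1}F(\fl{xq},\fl{sN};\fl{yq},\fl{tN}),\qquad s<t .
\]
The positions $x,y$ range over $\R$, $[0,\infty)$, and $[0,1]$, respectively. The symbol $\Rightarrow$ means convergence in distribution, uniformly on compact sets.

We say that $c$ \emph{has strength} $\rho\in\R$ if $c=-\rho/h$, and has strength $-\infty$ if $c>0$ is fixed. These cases are the critical window and the subcritical phase. A fixed $c<0$ produces Gaussian fluctuations on a larger scale and is not considered.

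\subsection{Main results}

The half-space directed landscape is defined by the following result.

\begin{proposition}[{\cite[Theorem~1.1]{DZ}}]\label{prop:DZ}
In exponential LPP, if $c$ has strength $\rho\in[-\infty,\infty)$, then $\cH_N\Rightarrow\cH^\rho$. The limit is a random continuous function whose law depends only on $\rho$.
\end{proposition}

Our first theorem is the positive-temperature counterpart.

\begin{theorem}\label{thm:half}
In the log-gamma polymer with any $\theta>0$, if $c$ has strength $\rho\in[-\infty,\infty)$, then $\cH_N\Rightarrow\cH^\rho$.
\end{theorem}

The convergence includes endpoints on the wall. In particular, the profile shown to be tight in \cite{BCD24} converges, after normalization, to $x\mapsto\cH^\rho(0,0;x,1)$.

Our second theorem constructs the limit with two walls.

\begin{theorem}\label{thm:strip}
For all $\rho,\rho'\in[-\infty,\infty)$ there is a random continuous function $\cS^{\rho,\rho'}$ on $\{(x,s;y,t):x,y\in[0,1],\ s<t\}$ with the following property. In exponential LPP, and in the log-gamma polymer with any $\theta>0$, if $c,c'$ have strengths $\rho,\rho'$, then
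\[
\cS_N\Rightarrow\cS^{\rho,\rho'} .
\]
The limit is stationary in time and has independent increments on disjoint time intervals. For $s<r<t$ it satisfies
\[
\cS^{\rho,\rho'}(x,s;y,t)=\max_{z\in[0,1]}\bigl(\cS^{\rho,\rho'}(x,s;z,r)+\cS^{\rho,\rho'}(z,r;y,t)\bigr).
\]
\end{theorem}

This gives the KPZ fixed point on an interval with open boundaries.

\begin{corollary}\label{cor:fp}
In the setting of Theorem~\ref{thm:strip}, suppose $f_N\to f$ uniformly on $[0,1]$, with $f$ continuous. Then, as functions of $(y,t)\in[0,1]\times(0,\infty)$,
\[
h^{-1}\bigoplus_{k=0}^{W}\bigl(hf_N(k/q)+F(k,0;\fl{yq},\fl{tN})\bigr)
\Rightarrow\max_{x\in[0,1]}\bigl(f(x)+\cS^{\rho,\rho'}(x,0;y,t)\bigr).
\]
The convergence is joint over finitely many initial conditions. The limit is a time-homogeneous Markov process on $C[0,1]$.
\end{corollary}

\subsection{Idea of proof}

For comparison, the argument of \cite{Lou} rests on two facts. The partition functions across a region depend on only one of its two gRSK patterns. Given its shape, that pattern has the same law in half-space and full-space environments. Lou applies this to a diagonal square. The resulting identity is conditional on the shape, and it concerns boxes that cross the diagonal completely. For a scaling limit we need an unconditional identity that covers all endpoints.

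We get one by replacing regions that are two columns wide. For these the shape laws can be matched exactly, at the price of carrying along one extra column. To a column with weights $\omega_0,\omega_1,\dots$, indexed by level, associate the matrix with entries $\sum_{r=l}^{k+1}\omega_r$ for $k\ge0$ and $0\le l\le k+1$, and $-\infty$ for $l>k+1$. Multiply matrices by
\[
(A\otimes A')(k,l)=\bigoplus_{r\ge0}\bigl(A(k,r)+A'(r,l)\bigr).
\]
The half-space free energy $F_n^c=F(\cdot,0;\cdot,n)$ is a product of $n$ independent column matrices.

\begin{proposition}\label{prop:bridge}
Let $c>-\theta$, and let $U$ be the matrix of an independent column all of whose weights have parameter $\theta+c$. In both models, jointly in all entries,
\[
U\otimes F_n^c\disteq F_n^\theta\otimes U .
\]
\end{proposition}

When $c=\theta$, the boundary weights have the bulk law. Thus $F_n^\theta$ is a full-space model with its paths confined to a half-plane, and its limit can be deduced from full-space convergence.

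In the limit, $U$ becomes a Brownian motion. The left side of the identity becomes this Brownian motion reflected upward off the unknown limit of $F_n^c$. We show by a change of measure that the law of the reflected process determines the law of the barrier. Since the identity holds in both models, their limits agree.

Over short times, the strip is covered by two half-space models that share their bulk weights. We must identify the joint law of their limits. To do so we remove a thin window from the middle. This makes the two sides independent, and the Efron--Stein inequality shows that a negligible amount of information is lost.

\begin{remark}
For paths starting at the corner, exchanges between the boundary parameter and a row or column parameter go back to \cite{BR}. See \cite{BBC,BC} for the polymer and \cite{Par} for the stochastic heat equation; further half-space symmetries appear in \cite[Section~2]{DZ}. Here we need the identity jointly in both endpoints, and we need to invert it. The idea of identifying a KPZ limit by testing it against Brownian data is due to Vir\'ag \cite{Vir}.
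\end{remark}

\subsection{Organization of the text}

Section~\ref{sec:prelim} lists the results that we quote and proves three tools: the two-column replacement, the inversion of Brownian reflection, and a localization lemma. Section~\ref{sec:main} proves the results stated above. Appendix~\ref{app} contains two estimates used there.

\section{Preliminary results}\label{sec:prelim}

\subsection{Known limits and estimates}

Besides Proposition~\ref{prop:DZ}, we use the following results.

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite{DV}, \cite[Theorem~1.6]{Zha25})} In both models, $\cL_N\Rightarrow\cL$, the directed landscape. It is continuous and has independent increments on disjoint time intervals.
\item \textup{(\cite[Corollary~10.7]{DOV}, \cite[Theorem~1.6]{DZ})} Let $G$ be $\cL$ or $\cH^\rho$, and let $T>0$. There is a random $C$, with all moments finite, such that
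\begin{equation}\label{eq:shape}
\Bigl|G(x,s;y,t)+\frac{(x-y)^2}{t-s}\Bigr|\le C(t-s)^{0.3}(1+|x|+|y|)
\end{equation}
for all $x,y$ and all $-T\le s<t\le T$.
\item \textup{(\cite{BBP,BCD21})} In either full-space model, give the weights in column $n$ the parameter $\theta-\rho/h$, where $\rho\in\R$. If $n/N$ converges in $(0,\infty)$, then $h^{-1}F(0,0;0,n)$ is tight.
\item \textup{(\cite[Section~3.3]{BSS})} Consider the full-space polymer. For all $a_0,w>0$ there are $C,\kappa,n_0>0$ such that the following holds for $n\ge n_0$, $|l|\le a_0n^{2/3}$, and $a\ge0$. Take the up-right paths from the site $(0,0)$ to the site $(n+l,n-l)$ that stay within $wn^{2/3}$ of the straight segment. Their free energy is below $-an^{1/3}$ with probability at most $Ce^{-\kappa a}$.
\end{enumerate}
\end{proposition}

Some of these papers, and \cite{DZ}, use the row index as time. This changes rescaled times by $O(N^{-1/3})$, which does not affect locally uniform convergence to a continuous limit.

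We use three conventions throughout. First, an $\oplus$-sum of $n$ terms exceeds their maximum by at most $\log n$. Also, with probability tending to one, all weights in a region of polynomial size are $O(\log N)$. So after division by $h$, we make an error $o(1)$ when we replace an $\oplus$-sum of polynomially many terms by a maximum, or change a bounded number of weights.

Second, we use Skorokhod's theorem to turn convergence in distribution into almost sure convergence. The coupling is always extended to the underlying weights.

Third, in limiting arguments all free energies are divided by $h$. We say that a path \emph{visits} $a\in\R$ if $k_i=\fl{aq}$ for some $i$. Since $k_i$ rises by at most one at each step, a path that crosses this level and returns must visit it.

In each geometry we have
\begin{equation}\label{eq:comp}
F(k,m;l,n)=\bigoplus_r\bigl(F(k,m;r,i)+F(r,i;l,n)\bigr),\qquad m<i<n .
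\end{equation}
In particular, free energies are superadditive under concatenation.

\subsection{Replacing two columns}

Consider two adjacent columns with rows $1,\dots,n$. Give the weights in the first column parameter $a$, and those in the second parameter $b$. For $j\le j'$, let $A^{a,b}(j,j')$ be the free energy of up-right paths from row $j$ of the first column to row $j'$ of the second.

The matrix $A^{a,b}$ is a function of one gRSK pattern of this array. Given the shape, the law of that pattern does not involve $a$ or $b$, and the law of the shape is symmetric in them. This gives the next lemma, which is a case of the invariances in \cite{Dau}. For completeness we write out the replacement, using the matrix encoding of \cite{NY} and the beta--gamma coupling of \cite{Sep}.

\begin{lemma}\label{lem:swap}
In both models, $A^{a,b}\disteq A^{b,a}$ as random matrices.
\end{lemma}

\begin{proof}
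The centering is the same on both sides, so we omit it. Assume $a<b$ and consider the polymer. Write the multiplicative weights as $1/g_j$ and $1/g_j'$, where $g_j\sim\mathrm{Gamma}(a)$ and $g'_j\sim\mathrm{Gamma}(b)$.

The upper triangular matrix with entries $(g_j\cdots g_{j'})^{-1}$ has inverse $\mathrm{diag}(g)-S$, where $S(j,j')=\mathbf 1_{j'=j+1}$. Hence the matrix with entries $\exp A^{a,b}(j,j')$ is the inverse of $(\mathrm{diag}(g')-S)(\mathrm{diag}(g)-S)$. It therefore depends only on the numbers $g_jg_j'$ and $g_j'+g_{j+1}$.

Take an independent $J_0\sim\mathrm{Gamma}(b-a)$, and define recursively
\[
\tilde g_j=g_j+J_{j-1},\qquad \tilde g_j'=g_j'g_j/\tilde g_j,\qquad J_j=g_j'-\tilde g_j' .
\]
By the beta--gamma algebra and induction, the variables $\tilde g_j\sim\mathrm{Gamma}(b)$, $\tilde g'_j\sim\mathrm{Gamma}(a)$, and $J_j\sim\mathrm{Gamma}(b-a)$ are independent of each other and of all earlier $\tilde g_i,\tilde g_i'$. Moreover,
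\[
\tilde g_j\tilde g_j'=g_jg_j',\qquad \tilde g_j'+\tilde g_{j+1}=g_j'+g_{j+1}.
\]
So $(\tilde g,\tilde g')$ produces the same matrix as $(g,g')$, with the parameters exchanged.

For LPP, apply this with parameters $\varepsilon a,\varepsilon b$, multiply the free energies by $\varepsilon$, and let $\varepsilon\to0$.
\end{proof}

\subsection{Inverting Brownian reflection}

\begin{lemma}\label{lem:invert}
Let $G_1,\dots,G_r$ be random left-continuous functions on $[0,\infty)$, each the sum of a continuous function and a nonincreasing function. Let $B$ be an independent Brownian motion from $0$, with variance $2$ and drift $2\rho$. Set
\[
L_i(x)=\sup_{0\le z\le x}\bigl(G_i(z)-B(z)\bigr),\qquad Y_i=B+L_i .
\]
For fixed $\rho\in\R$, the law of $(Y_1,\dots,Y_r)$ determines the finite-dimensional distributions of $(G_1,\dots,G_r)$.
\end{lemma}

\begin{proof}
Each $L_i$ is continuous and nondecreasing. We have $Y_i\ge G_i$ and $Y_i(0)=G_i(0)$. Also, $L_i$ is constant on any closed interval on which $\min Y_i>\sup G_i$.

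Fix $0<x_1<\dots<x_m$ and indices $i_1,\dots,i_m$. Fix numbers $a_j$ with $\PP(G_{i_j}(x_j)=a_j)=0$. Take $\varepsilon$ so small that the windows $[\alpha_j,x_j]$, with $\alpha_j=x_j-\varepsilon$, are disjoint and lie in $(0,\infty)$. Let
\[
\tau_j=x_j\wedge\inf\{x\ge\alpha_j:Y_{i_j}(x)\le a_j\},
\]
and write $\Delta_j$ for an increment over $[\alpha_j,\tau_j]$. For $K>0$, define
\[
\Phi=\exp\Bigl(-K\sum_j\Delta_jY_{i_j}+(2\rho K-K^2)\sum_j(\tau_j-\alpha_j)\Bigr).
\]
This is a function of $Y$ alone.

Condition on $G$. The $\tau_j$ are then stopping times for $B$. Substituting $Y_i=B+L_i$ and applying Girsanov's theorem gives
\begin{equation}\label{eq:girsanov}
\E[\Phi\mid G]=\E^{*}\exp\Bigl(-K\sum_j\Delta_jL_{i_j}\Bigr)\in[0,1].
\end{equation}
Under the new measure $\PP^*$, the process $B$ is a Brownian motion $\beta$, with the original variance and drift, plus an extra drift $-2K$ on the intervals $[\alpha_j,\tau_j]$. We evaluate \eqref{eq:girsanov} in two cases.

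Suppose that $\sup_{[\alpha_j,x_j]}G_{i_j}<a_j$ for every $j$. For each $j$, either $\tau_j=\alpha_j$ or $Y_{i_j}\ge a_j$ on $[\alpha_j,\tau_j]$. Either way $\Delta_jL_{i_j}=0$, so \eqref{eq:girsanov} equals $1$.

Suppose instead that $\inf_{[\alpha_j,x_j]}G_{i_j}>a_j$ for some $j$. Then $\tau_j=x_j$ and $Y_{i_j}(x_j)\ge a_j$. Let $\|\cdot\|$ be the supremum norm on $[0,x_m]$. The extra drift is nonpositive, so $Y_{i_j}(\alpha_j)\le\|G_{i_j}\|+2\|\beta\|$. Also $\Delta_jB\le2\|\beta\|-2K\varepsilon$. Hence
\[
\Delta_jL_{i_j}\ge 2K\varepsilon+a_j-\|G_{i_j}\|-4\|\beta\|,
\]
and \eqref{eq:girsanov} tends to $0$ as $K\to\infty$.

By left-continuity, almost surely one of these cases holds for all small $\varepsilon$. It is the first case exactly when $G_{i_j}(x_j)<a_j$ for all $j$. So for every bounded measurable $\varphi$,
\[
\lim_{\varepsilon\to0}\limsup_{K\to\infty}
\Bigl|\E[\varphi(Y(0))\Phi]-\E\Bigl[\varphi(G(0))\prod_j\mathbf 1_{G_{i_j}(x_j)<a_j}\Bigr]\Bigr|=0 .
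\]
This determines the joint law of $G(0)$ and the values $G_{i_j}(x_j)$. The case of repeated positive points $x_j$ follows by left-continuity.
\end{proof}

\subsection{Localization of paths}

\begin{lemma}\label{lem:local}
Let $G_N$ be the rescaled free energy of a full-space or half-space model. Suppose that almost surely $G_N\to G$ locally uniformly, where $G$ satisfies \eqref{eq:shape}. Fix $T,M>0$, and restrict all times to $[-T,T]$. Almost surely the following hold.
\begin{enumerate}
\item There is a finite $C$ such that for each $\sigma\in(0,1]$,
\[
G_N(x,s;y,t)\le C(1+|x|+|y|)-\frac{(x-y)^2}{t-s+\sigma}+o(1),
\]
uniformly over bounded $x,y$ and all $s,t$ with $\fl{sN}<\fl{tN}$.
\item For fixed endpoints, the $\limsup_N$ of the free energy of the paths that visit $a$ tends to $-\infty$ as $a\to\infty$.
\item There is $\delta_0>0$, depending only on $G,T,M$, with the following property. Let $\delta=t-s\le\delta_0$ and $x,y,a\in[-M,M]$. Suppose $x,y$ are on the same side of $a$, at distance at least $\delta^{0.45}$ from it. Then deleting the paths that visit $a$ changes $G_N(x,s;y,t)$ by $o(1)$. The error is uniform when $\delta$ is bounded away from $0$.
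\end{enumerate}
\end{lemma}

\begin{proof}
By superadditivity,
\[
G_N(x,s;y,t)\le G_N(x,s-\sigma;y,t)-G_N(x,s-\sigma;x,s).
\]
Both terms on the right have duration at least $\sigma$, so they converge uniformly. Now \eqref{eq:shape} gives (1).

For (2) and (3), split a path at a time $r$ at which it visits $a$. There are $O(N)$ choices of $r$. By (1), the paths that visit $a$ have free energy at most
\[
2C(1+|x|+|y|+|a|)-\frac{(|x-a|+|y-a|)^2}{t-s+2\sigma}+o(1).
\]
This proves (2). In the setting of (3), the numerator is at least $(x-y)^2+4\delta^{0.9}$. If $\sigma\le\delta^2\le1$, the bound is at most
\[
C'-(x-y)^2/\delta-\delta^{-0.1}+o(1),
\]
with $C'$ independent of $\delta$. For small $\delta$, this is below $G_N(x,s;y,t)-1$ by \eqref{eq:shape}. The deleted paths then carry at most a fraction $e^{-h}$ of the partition function. In LPP they are not optimal.
\end{proof}

\section{Scaling limits for models with boundaries}\label{sec:main}

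\subsection{Correspondence between boundary parameters}

\begin{proof}[Proof of Proposition~\ref{prop:bridge}]
First let $n=1$, and call the two columns $i$ and $i+1$. A path that ends at a level $l\ge1$ uses only rows $j\le i$. In these rows both columns are present in full. Their parameters are $(\theta+c,2\theta)$ in $U\otimes F_1^c$, and $(2\theta,\theta+c)$ in $F_1^\theta\otimes U$. By Lemma~\ref{lem:swap}, the entries with $l\ge1$ have the same joint law in the two products.

In both products, the entry $(k,0)$ is the entry $(k,1)$ plus the weight at the site $(i+1,i+1)$. This weight is independent of the others, and in both products it has parameter $\theta+c$. This proves the case $n=1$.

For general $n$, move $U$ past one column at a time. At each step the product of the two factors involved is independent of all other factors, so the law of the whole product is unchanged.
\end{proof}

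\subsection{The wall with bulk weights}

Let $\cR_N^a$ be the rescaled full-space free energy of the paths with $k_i\ge\fl{aq}$ for all $i$. Then $\cR_N:=\cR_N^0$ is the half-space model with $c=\theta$. Write $\cR=\cH^{-\infty}$. It is suggested in \cite{DZ} that $\cR$ arises by confining paths in $\cL$, and the next proof follows that picture.

\begin{proposition}\label{prop:neutral}
In both models, $\cR_N\Rightarrow\cR$.
\end{proposition}

\begin{proof}
For LPP this is Proposition~\ref{prop:DZ}. Mark the LPP quantities with a hat. Couple the two models so that $\cL_N$ and $\hat\cL_N$ converge almost surely to the same $\cL$. Fix $u=(x,s;y,t)$ and $a<b\le\min(x,y)$. We claim that
\begin{equation}\label{eq:sandwich}
\limsup_N\cR_N^b(u)\le\liminf_N\hat\cR_N^a(u),\qquad
\limsup_N\hat\cR_N^b(u)\le\liminf_N\cR_N^a(u).
\end{equation}
Take a large $M$ and an equally spaced partition $s=t_0<\dots<t_n=t$. Put
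\[
\Sigma=\max\Bigl\{\sum_j\cL(z_j,t_j;z_{j+1},t_{j+1}):z_0=x,\ z_n=y,\ z_j\in[b,M]\Bigr\}.
\]
By \eqref{eq:comp}, the paths counted in $\cR_N^b(u)$ that do not visit $M$ have free energy at most $\Sigma+o(1)$. If $n$ is large, Lemma~\ref{lem:local}(3) and superadditivity give $\hat\cR_N^a(u)\ge\Sigma-o(1)$. Now let $M\to\infty$ and use Lemma~\ref{lem:local}(2). This proves the first inequality in \eqref{eq:sandwich}. The second follows by exchanging the models.

For $0<\varepsilon\le\min(x,y)$ we obtain
\[
\hat\cR_N^{\varepsilon}(u)-o(1)\le\cR_N(u)\le\hat\cR_N^{-\varepsilon}(u)+o(1).
\]
By translation invariance and Proposition~\ref{prop:DZ}, the outer terms converge in law, jointly in $u$, to $\cR(x\mp\varepsilon,s;y\mp\varepsilon,t)$. Let $\varepsilon\to0$. Since $\cR$ is continuous, the finite-dimensional distributions of $\cR_N$ at points with $x,y>0$ converge to those of $\cR$. Lemma~\ref{lem:upgrade} completes the proof.
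\end{proof}

\subsection{Convergence in the half-space}

\begin{proposition}\label{prop:sheet}
Let $c$ have strength $\rho\in\R$, and fix $s<t$. In the log-gamma polymer,
\[
\cH_N(\cdot,s;\cdot,t)\Rightarrow\cH^\rho(\cdot,s;\cdot,t).
\]
\end{proposition}

\begin{proof}
We omit $s,t$ from the notation. Steps 1--3 apply to both models. For large $N$ we have $c<\theta$. We can therefore couple the weights at level $0$ so that those of $\cH_N$ dominate those of $\cR_N$, with all other weights equal. Then $D_N:=\cH_N-\cR_N\ge0$.

\smallskip
\emph{Step 1: $D_N(x,y)$ is nonincreasing in each variable.}
For $x<x'$ we must show that
\[
\cH_N(x',y)+\cR_N(x,y)\le\cH_N(x,y)+\cR_N(x',y).
\]
Take a path $\pi'$ from $x'$ and a path $\pi$ from $x$, both ending at $y$. Exchange their initial segments up to their first common site. This map on pairs of paths is injective.

The initial segment of $\pi'$ is separated from the wall by $\pi$, so it has the same weight in both environments. The initial segment of $\pi$ moves to the environment with larger weights. Thus the total weight does not decrease, which proves the inequality. For the variable $y$, exchange the final segments after the last common site.

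\smallskip
\emph{Step 2: the right side of Proposition~\ref{prop:bridge}.}
Take $n=\fl{tN}-\fl{sN}$. Let $\xi_r$ be the weights of $U$, and put $B_N(x)=h^{-1}\sum_{r=0}^{\fl{xq}}\xi_r$. In both models,
\[
\E\xi_r=\mu(\theta+c)-\mu(\theta),\qquad \Var\xi_r=|\mu'(\theta+c)| .
\]
By Donsker's theorem and the choice of $q$, we have $B_N\Rightarrow B$, a Brownian motion with variance $2$ and drift $2\rho$. We claim that, in finite-dimensional distributions,
\begin{equation}\label{eq:right}
h^{-1}(F_n^\theta\otimes U)(\fl{xq},\fl{yq})\longrightarrow
\max_{z\ge y}\bigl(\cR(x,z)+B(z)-B(y)\bigr),
\end{equation}
with $B$ independent of $\cR$.

By Proposition~\ref{prop:neutral}, it suffices to show that intermediate levels $r\ge K:=\fl{Mq}$ are negligible when $M$ is large. Let $F$ denote the full-space matrix for the same $n$ columns. For $k\le K\le r$, exchanging paths at a crossing gives
\[
F_n^\theta(k,r)\le F(k,r)\le F(k,K)-F(K,K)+F(K,r).
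\]
So these levels contribute at most
\[
\cL_N(x,M)-\cL_N(M,M)+B_N(M)-B_N(y)+h^{-1}\bigoplus_r\bigl(F(K,r)+U(r,K)\bigr)+o(1).
\]
The law of the $\oplus$-term does not depend on $M$, and it is tight by Proposition~\ref{prop:known}(3). By \eqref{eq:shape}, the limit of the other terms is $-M^2/(t-s)+O(M)$. This proves \eqref{eq:right}.

\smallskip
\emph{Step 3: the left side.}
Let $Y_N(x,y)=h^{-1}(U\otimes F_n^c)(\fl{xq},\fl{yq})$. Then
\begin{equation}\label{eq:leftN}
Y_N(x,y)=B_N(x)+\max_{0\le z\le x+1/q}\bigl(\cR_N(z,y)+D_N(z,y)-B_N(z)\bigr)+o(1).
\end{equation}
By Proposition~\ref{prop:bridge} and Step 2, $Y_N(0,0)$ is tight. Hence so is $D_N(0,0)$, and by Step 1 so is every $D_N(x,y)$.

Any subsequence therefore has a further subsequence along which we may assume the following, almost surely: $\cR_N\to\cR$ and $B_N\to B$ locally uniformly, and $D_N\to D$ on $\Q_{\ge0}^2$. Here $B$ is independent of $(\cR,D)$. For rational $y$, define
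\[
\bar D(0,y)=D(0,y),\qquad \bar D(x,y)=\inf_{z\in\Q\cap[0,x)}D(z,y)\quad(x>0),\qquad G=\cR+\bar D .
\]
Each $G(\cdot,y)$ satisfies the assumptions of Lemma~\ref{lem:invert}.

In \eqref{eq:leftN}, move $z$ to the nearest point on its left in a fine rational mesh of $[0,x]$ containing $0$. This does not decrease $D_N$, and it changes the other terms by a small amount. So the maximum converges to the supremum of $\cR+D-B$ over rational $z\le x$. Equivalently,
\begin{equation}\label{eq:left}
Y_N(x,y)\longrightarrow B(x)+\sup_{0\le z\le x}\bigl(G(z,y)-B(z)\bigr).
\end{equation}

\smallskip
\emph{Step 4: identification.}
By Proposition~\ref{prop:bridge}, the limits in \eqref{eq:left} and \eqref{eq:right} have the same law. The law of the latter does not depend on the model or the subsequence. For LPP, $G$ has the law of $\cH^\rho$, by Proposition~\ref{prop:DZ}. Apply Lemma~\ref{lem:invert} to the functions $G(\cdot,y_i)$, for finitely many rational $y_i$. It shows that for the polymer, too, $G$ has the finite-dimensional distributions of $\cH^\rho$.

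In particular, $\bar D$ almost surely extends continuously from $\Q_{\ge0}^2$ to $[0,\infty)^2$. For rational $x<x'$ we have $\bar D(x',y)\le D(x,y)\le\bar D(x,y)$, so $D=\bar D$. Thus the functions $D_N$ are monotone in each variable and converge on $\Q_{\ge0}^2$ to a continuous function. They therefore converge locally uniformly, and so does $\cH_N=\cR_N+D_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
By Lemma~\ref{lem:upgrade}, it suffices to prove convergence of finite-dimensional distributions at points with $x,y>0$.

Suppose first that $\rho\in\R$. Step 1 above gives
\[
\cH_N(x,s;y,t)\le\cL_N(x,s;y,t)+D_N^{s,t}(0,0),
\]
where the last term is tight. Fix $s<r<t$. By this bound and Lemma~\ref{lem:local}(2), the half-space paths that are above position $M$ at time $r$ have free energy tending to $-\infty$ in probability, as $N\to\infty$ and then $M\to\infty$.

Now take finitely many times $t_0<\dots<t_m$. The sheets $\cH_N(\cdot,t_j;\cdot,t_{j+1})$ are independent, and they converge by Proposition~\ref{prop:sheet}. By \eqref{eq:comp} and the preceding paragraph, the values $\cH_N(x,t_i;y,t_j)$ converge jointly to the $(\max,+)$ compositions of the limiting sheets. The same holds for LPP, with the same limiting sheets. So these limits are the finite-dimensional distributions of $\cH^\rho$.

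Suppose next that $c>0$ is fixed. Let $u=(x,s;y,t)$ with $x,y>0$. Keeping only the paths that avoid level $0$ gives $\cH_N(u)\ge\cR_N^{1/q}(u)$. By Proposition~\ref{prop:neutral} and translation invariance, the right side converges in law to $\cR(u)$, jointly in $u$.

For any $\rho\in\R$ and large $N$, the variable $\cH_N(u)$ is stochastically dominated by its counterpart of strength $\rho$. Taking $z=x$ in \eqref{eq:left}, we see that $\cH^\rho(u)$ is stochastically dominated by the limit in \eqref{eq:right}. That limit decreases to $\cR(u)$ as the drift $2\rho$ tends to $-\infty$. So $\cH_N(u)$ and $\cR_N^{1/q}(u)$ have the same limit law. Since they are ordered, their difference tends to $0$ in probability. This gives the required joint convergence.
\end{proof}

\subsection{Subsequential limits on the strip}

Take a full-space environment and two independent sequences of boundary weights, for levels $0$ and $W+1$. From these build $\cL_N$, $\cH_N$, and $\cS_N$. Also build the model $\tilde\cH_N$ that has only the upper wall, so that its paths satisfy $k_i\le W$.

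Rotation by $180$ degrees turns $\tilde\cH_N$ into a half-space model. By Theorem~\ref{thm:half} or Proposition~\ref{prop:DZ}, it converges to a process with the law of $\cH^{\rho'}(1-y,-t;1-x,-s)$. Parts (1) and (3) of Lemma~\ref{lem:local} apply to it without change.

Every subsequence has a further subsequence along which we may assume
\begin{equation}\label{eq:triple}
(\cH_N,\cL_N,\tilde\cH_N)\to(\cH,\cL,\tilde\cH)\qquad\text{almost surely, locally uniformly.}
\end{equation}
The three marginal laws are known. Their joint law has not yet been identified.

Restrict times to $[-T,T]$, and put $b=1/20$. Choose $\delta_0$ so that Lemma~\ref{lem:local}(3) holds for all three models with $M=1$, and so that $\delta_0^{0.45}\le b$. Deleting the paths that visit $0.05$ or $0.95$ shows that
\begin{equation}\label{eq:agree}
\cH=\cL=\tilde\cH\qquad\text{when }x,y\in[0.1,0.9]\text{ and }t-s\le\delta_0 .
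\end{equation}
For $x,y\in[0,1]$ with $|x-y|\le b$, let $\Lambda(x,s;y,t)$ equal $\cH(x,s;y,t)$ if $x\le1/2$, and $\tilde\cH(x,s;y,t)$ otherwise. By \eqref{eq:agree}, $\Lambda$ is continuous where $t-s\le\delta_0$.

\begin{proposition}\label{prop:patch}
Under \eqref{eq:triple}, almost surely $\cS_N$ converges locally uniformly to a continuous function $\cS$. On each compact set, for all sufficiently large $n$,
\begin{equation}\label{eq:patch}
\cS(x,s;y,t)=\max\sum_{j=0}^{n-1}\Lambda(z_j,t_j;z_{j+1},t_{j+1}),\qquad t_j=s+\frac jn(t-s).
\end{equation}
The maximum is over $z_j\in[0,1]$ with $z_0=x$, $z_n=y$, and $|z_{j+1}-z_j|\le b$.
\end{proposition}

\begin{proof}
Fix a compact set, on which all errors below are uniform. Denote the right side of \eqref{eq:patch} by $\Sigma_n$. For large $n$ it is finite and continuous.

Paths of $\cH_N$ from $x\le1/2$ that do not visit $0.95$ are strip paths with the same weights. The same is true of paths of $\tilde\cH_N$ that stay above $0.05$. So Lemma~\ref{lem:local}(3) and superadditivity give $\cS_N\ge\Sigma_n-o(1)$ for large $n$. In particular, $\cS_N$ is bounded below.

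For the upper bound, consider a strip path of duration at most $\delta$. Cut it each time it first moves a distance $b/2$ from its position at the previous cut, counting the start as a cut. Call a piece \emph{complete} if it ends in this way.

A piece that starts in $[0,1/2]$ cannot use the upper wall. A piece that starts in $(1/2,1]$ can use the lower wall only at its last site. So, up to one weight, each piece is a path of $\cH_N$ or of $\tilde\cH_N$. Apply Lemma~\ref{lem:local}(1) with $\sigma=\delta$ to each piece. There are polynomially many choices for each cut. Hence the paths with exactly $m$ complete pieces have free energy at most
\[
(m+1)C-\frac{mb^2}{8\delta}.
\]
Here $C$ does not depend on $\delta$, and for large $N$ the bound holds for all $m$ at once.

For small $\delta$ we may sum over $m$. We find that all paths of duration at most $\delta$ between given endpoints have free energy at most $C+1$. Those with a complete piece have free energy at most $2C+1-b^2/(8\delta)$. The first bound, with one fixed $\delta$, and \eqref{eq:comp} give a constant $C'\ge0$ such that $\cS_N\le C'$ at all times in $[-T,T]$.

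Now take $\delta=2T/n$. Call a path \emph{wild} if, in some slab $[t_j,t_{j+1}]$, it moves a distance $b/2$ from its position at time $t_j$. The wild paths have free energy at most
\[
2C'+2C+1-\frac{b^2}{8\delta}+o(1).
\]
They are therefore negligible when $n$ is large. In each slab, any other path is a path of $\cH_N$ if it starts in $[0,1/2]$, and a path of $\tilde\cH_N$ otherwise. Hence $\cS_N\le\Sigma_n+o(1)$.
\end{proof}

\subsection{Uniqueness of the limit on the strip}

Let $\delta$ be a negative power of $2$. Put $\eta=\delta^{0.45}$ and $I=[0.1,0.9]$. A \emph{$\delta$-slab} is an interval $[j\delta,(j+1)\delta]\subseteq[-T,T]$. Suppose $u=(x,s;y,t)$ has $x,y\in I$ and $s,t\in\delta\Z\cap[-T,T]$. Define
\[
\cL^\delta(u)=\max\Bigl\{\sum_{j=0}^{n-1}\cL(z_j,t_j;z_{j+1},t_{j+1}):z_0=x,\ z_n=y,\ z_j\in I\Bigr\},
\]
where $t_j=s+j\delta$ and $n=(t-s)/\delta$.

For $a\in[0.4,0.6]$, let $\cG_{a,\delta}$ be generated by those values of $\cL$ across single $\delta$-slabs whose endpoints are both in $[0.1,a-\eta]$ or both in $[a+\eta,0.9]$. Lemma~\ref{lem:glue} shows that for each fixed $u$ with dyadic times,
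\begin{equation}\label{eq:glue}
\int_{0.4}^{0.6}\E\Var\bigl(\cL^\delta(u)\mid\cG_{a,\delta}\bigr)\,da\longrightarrow0\qquad\text{as }\delta\to0 .
\end{equation}

\begin{proposition}\label{prop:unique}
The law of $\cS$ in Proposition~\ref{prop:patch} depends only on $\rho$ and $\rho'$.
\end{proposition}

\begin{proof}
Take two limits \eqref{eq:triple}, possibly from different models or subsequences. Mark the second with a star. Fix finitely many points with dyadic times, and fix $\varepsilon>0$.

Choose a negative power of two, $\delta_1$, so small that each limit has the following property with probability at least $1-\varepsilon$: we have $\delta_1\le\delta_0$, and \eqref{eq:patch} holds at the chosen points with $\delta_1$-slabs. We will couple the two limits so that, when both have this property, $\Lambda$ and $\Lambda^*$ are uniformly close across all $\delta_1$-slabs.

Let $\mathcal K$ be the compact set of $u=(x,s;y,t)$ such that $[s,t]$ is a $\delta_1$-slab, $x\in[1/4,3/4]$, and $|x-y|\le b$. By \eqref{eq:glue}, we can choose $a=a(\delta)$ so that
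\begin{equation}\label{eq:choice}
\E\Var\bigl(\cL^\delta(u)\mid\cG_{a,\delta}\bigr)\to0\qquad\text{as }\delta\to0,
\end{equation}
for every $u$ in a countable dense subset of $\mathcal K$.

Let $\cU_-$ consist of the values of $\cH$ across single $\delta$-slabs with both endpoints in $[0,a-\eta]$. Let $\cU_+$ consist of those of $\tilde\cH$ with both endpoints in $[a+\eta,1]$. Their separate laws depend only on $\rho,\rho'$.

On the event $\{\delta\le\delta_0\}$, Lemma~\ref{lem:local}(3) expresses $\cU_-$ and $\cU_+$ as limits of free energies of paths that do not visit $a$. These two families of free energies use disjoint sets of weights, so they are independent. Testing against bounded continuous functions of finitely many coordinates, we find that the law of $\cU=(\cU_-,\cU_+)$ is within total variation distance $3\PP(\delta>\delta_0)$ of the product of its marginals.

We may therefore couple the two limits so that $\cU=\cU^*$ with probability tending to one as $\delta\to0$. Let $A$ be the event that $\cU=\cU^*$ and that both limits have the property above. Work on $A$, with $\delta<\delta_1$. Let $u=(x,s;y,t)$ cross a $\delta_1$-slab, with $|x-y|\le b$.

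Suppose $x\le1/4$. By Lemma~\ref{lem:local}(3), the paths that visit $0.35$ do not affect $\Lambda(u)=\cH(u)$. Together with superadditivity, this shows that $\Lambda(u)$ is the maximum of the sums of $\cH$ over $\delta$-slabs, with intermediate positions in $[0,0.35]$. Since $a-\eta\ge0.35$, this is a function of $\cU_-$. Hence $\Lambda(u)=\Lambda^*(u)$. The case $x\ge3/4$ is the same, using $\cU_+$.

Suppose $u\in\mathcal K$. Then \eqref{eq:agree} and the same argument give $\Lambda(u)=\cL(u)=\cL^\delta(u)$. By \eqref{eq:agree} again, the variables that generate $\cG_{a,\delta}$ equal coordinates of $\cU$, so they agree in the two limits. The conditional expectation $\E[\cL^\delta(u)\mid\cG_{a,\delta}]$ is the same function of these variables in both limits, because $\cL$ and $\cL^*$ have the same law. By \eqref{eq:choice},
\[
(\cL(u)-\cL^*(u))\mathbf 1_A\to0\qquad\text{in probability as }\delta\to0,
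\]
for $u$ in a dense subset of $\mathcal K$. Both functions are continuous and their laws do not depend on $\delta$, so this convergence is uniform on $\mathcal K$.

By \eqref{eq:patch}, $(\cS-\cS^*)\mathbf 1_A\to0$ in probability at the chosen points. Also $\liminf_{\delta\to0}\PP(A)\ge1-2\varepsilon$. Since $\varepsilon$ is arbitrary, $\cS$ and $\cS^*$ have the same finite-dimensional distributions at dyadic times. By continuity they have the same law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
Propositions~\ref{prop:patch} and \ref{prop:unique} give the convergence. Stationarity and independence of increments hold in the discrete model and pass to the continuous limit. The composition law is the limit of \eqref{eq:comp}, since the intermediate position ranges over a compact interval.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
The left side differs from $\max_k\bigl(f_N(k/q)+\cS_N(k/q,0;y,t)\bigr)$ by at most $h^{-1}\log(W+1)$. So the convergence follows from Theorem~\ref{thm:strip}. The Markov property and time-homogeneity follow from the composition law, independence of increments, and stationarity.
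\end{proof}

\appendix
\section{Two estimates}\label{app}

The first lemma passes from finite-dimensional convergence away from the wall to uniform convergence up to the wall.

\begin{lemma}\label{lem:upgrade}
Consider the half-space log-gamma polymer, with $c$ of any strength in $[-\infty,\infty)$. Suppose that the finite-dimensional distributions of $\cH_N$ at points with $x,y>0$ converge to those of a random continuous function $G$ on $\{x,y\ge0,\ s<t\}$. Then $\cH_N\Rightarrow G$.
\end{lemma}

\begin{proof}
For $p=(x,s)$ in a bounded subset of $[0,\infty)\times\R$, and $j\ge0$, define
\[
p_j^\pm=\bigl(4^{-j}(\fl{4^jx}+2),\ 8^{-j}(\fl{8^js}\pm3)\bigr).
\]
Call $(p_{j+1}^+;p_j^+)$ and $(p_j^-;p_{j+1}^-)$ \emph{links of order $j$}. As $p$ varies, there are $O(32^j)$ such links. Each has duration between $8^{-j}$ and $4\cdot8^{-j}$. Its endpoints differ in position by at most $2\cdot4^{-j}$, and both are at distance at least $4^{-j-1}$ from the wall.

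Fix a large constant $n_1$, and let $j_N$ be the largest $j$ with $8^{-j}N\ge n_1$. For $j<j_N$, apply Proposition~\ref{prop:known}(4) to a link of order $j$, adjusting an endpoint by one site if parity requires it. Take $w$ so small that the paths there avoid the wall. This gives
\[
\PP\bigl(\cH_N(\text{link})<-2^{-j/2}\bigr)\le C\exp(-\kappa2^{j/2}).
\]
These bounds remain summable after multiplication by $32^j$.

If $n_1$ is large, there are half-space paths of bounded length from $p$ to $p_{j_N}^+$ and from $p_{j_N}^-$ to $p$. Their rescaled weights are $o(1)$, uniformly in $p$. By superadditivity, there are $\varepsilon_J\to0$ such that, with probability at least $1-\varepsilon_J-o(1)$,
\[
\cH_N(p;p_J^+)\ge-\varepsilon_J\quad\text{and}\quad\cH_N(p_J^-;p)\ge-\varepsilon_J\qquad\text{for all }p .
\]
On this event, for $(p;v)$ in a fixed compact set and $J$ large,
\[
\cH_N(p_J^+;v_J^-)-2\varepsilon_J\le\cH_N(p;v)\le\cH_N(p_J^-;v_J^+)+2\varepsilon_J .
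\]
For fixed $J$, the outer terms involve finitely many points, all away from the wall. They converge jointly to the corresponding values of $G$. Letting $J\to\infty$ and using uniform continuity of $G$ on compact sets proves the lemma.
\end{proof}

The second lemma says that a thin vertical window carries almost no information about the landscape. It is a form of the factorization property behind the theorem of Ganguly, Ginsburg, and Himwich \cite{GGH} that $\cL$ is a two-dimensional noise. We prove the version that we need.

\begin{lemma}\label{lem:glue}
The convergence \eqref{eq:glue} holds.
\end{lemma}

\begin{proof}
Let $f=\cL^\delta(u)$, and let $(z_j)$ be a measurably chosen maximizer. Put
\[
\Xi_j=\sup_{z,z'\in I}\Bigl|\cL(z,t_j;z',t_{j+1})+\frac{(z-z')^2}{\delta}\Bigr|,\qquad\Xi=\max_j\Xi_j .
\]
By \eqref{eq:shape}, every $L^p$ norm of $\Xi$ is $O(\delta^{0.3})$. Comparing the maximizer with the straight line gives
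\[
\frac1n\sum_j(z_{j+1}-z_j)^2\le C\delta^2+2\delta\Xi .
\]
By Cauchy--Schwarz, $n^{-1}\sum_j\E|z_{j+1}-z_j|\le C\delta^{0.65}$. Let $E_j(a)$ be the event that the interval between $z_j$ and $z_{j+1}$ meets $(a-\eta,a+\eta)$. Then
\begin{equation}\label{eq:visit}
\frac1n\sum_j\int_{0.4}^{0.6}\PP(E_j(a))\,da\le2\eta+C\delta^{0.65}\le C\delta^{0.45}.
\end{equation}

The slabs are independent. They remain independent given $\cG_{a,\delta}$, since each generating variable involves only one slab. Resample slab $j$ from its conditional law. Write $f^{(j)}$ and $\Xi_j'$ for the new values of $f$ and $\Xi_j$. The variable $\Xi_j'$ has the same law as $\Xi_j$.

Off $E_j(a)$, the old maximizer keeps its value, so $f^{(j)}\ge f$. On $E_j(a)$, it loses at most $\Xi_j+\Xi_j'$. The Efron--Stein inequality, applied conditionally, and H\"older's inequality give
\[
\E\Var(f\mid\cG_{a,\delta})\le\sum_j\E(f-f^{(j)})_+^2\le C\delta^{0.6}\sum_j\PP(E_j(a))^{0.95}.
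\]
Integrate over $a$, and use Jensen's inequality, \eqref{eq:visit}, and $n=O(\delta^{-1})$. The result is at most
\[
C\delta^{0.6-1+0.45\cdot0.95}=C\delta^{0.0275},
\]
which tends to zero.
\end{proof}

\end{document}
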